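\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}
\theoremstyle{definition}
\newtheorem{defn}[theo]{Definition}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\cc}{\mathfrak{c}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\mat}[4]{\begin{pmatrix}#1&#2\\#3&#4\end{pmatrix}}

\begin{document}
\title{A sub-Weyl bound for anticyclotomic twists in the depth aspect}
\author{Claude}
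\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the central value of the Rankin--Selberg $L$-function $L(s,\pi\times\pi_\chi)$ by a power of its conductor strictly smaller than the Weyl exponent $1/6$. Here $\pi$ is a fixed cuspidal representation of $\PGL_2$ over any number field, and $\chi$ is a ring class character of a fixed quadratic extension, increasingly ramified at one odd prime. The saving is an absolute constant. The main tool is a form of Vinogradov's method for point sets whose distribution is known only at a coarse scale.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Let $E/F$ be a quadratic extension of number fields and $\pi$ a cuspidal automorphic representation of $\PGL_2$ over $F$. A ring class character $\chi$ of $E$ induces an automorphic representation $\pi_\chi$ of $\GL_2$ over $F$. The central values of the degree four $L$-functions
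\[L(s,\pi\times\pi_\chi)=L(s,\pi_E\otimes\chi)\]
govern toric periods, the distribution of CM points, and the arithmetic of elliptic curves in anticyclotomic towers. We study their size when $\pi$ and $E$ are fixed and $\chi$ has conductor $\cc\p^n$, with $\p$ a fixed prime of norm $q$ and $n\to\infty$. All $L$-functions are taken without their Archimedean factors.

\subsection{The Weyl barrier}
The conductor of $L(s,\pi\times\pi_\chi)$ is $\asymp q^{4n}$. The convexity bound for the central value is therefore $q^{(1+\epsilon)n}$, and a bound of Weyl strength reads
\begin{equation}\label{Eq:Weyl}
L(1/2,\pi\times\pi_\chi)\ll q^{(2/3+\epsilon)n}.
\end{equation}
Subconvex bounds for this family come from the work of Michel \cite{Mic}, Harcos and Michel \cite{HM}, Venkatesh \cite{Ven}, and Michel and Venkatesh \cite{MV}; see Humphries and Yang \cite{HY} for recent progress. The Weyl exponent has been reached for Rankin--Selberg and triple product $L$-functions in Archimedean aspects \cite{JM,LLY,BJN}, and in hybrid level aspects \cite{HN,Hu}. The Archimedean counterpart of \eqref{Eq:Weyl} for periods along circles is due to Reznikov \cite{Rez}.

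Few $L$-functions have been bounded beyond this exponent. In the depth aspect, Mili\'cevi\'c \cite{Mil} did so for Dirichlet $L$-functions. For a fixed form on $\GL_2$ over $\Q$, the Weyl bound was proved by Good \cite{Good} in the $t$-aspect and by Blomer and Mili\'cevi\'c \cite{BM} for Dirichlet twists in the depth aspect. Holowinsky, Munshi, Sharma and Streipel \cite{HMSS} lowered Good's exponent by $1/174$, and remarked that their method can be adapted to the depth aspect for $\GL_2$. That is the result closest to ours. We know of no earlier bound stronger than \eqref{Eq:Weyl} for any non-dihedral $\pi$, even over $\Q$.

\subsection{Main results}
\subsubsection{The sub-Weyl bound}
\begin{theo}\label{Theo:main}
Let $E/F$ be a quadratic extension of number fields and $\pi$ a cuspidal automorphic representation of $\PGL_2(\A_F)$. Let $\p$ be a prime of $F$ of odd norm $q$, and $\cc$ an ideal coprime to $\p$. Then for every ring class character $\chi$ of $E$ of conductor $\cc\p^n$,
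\[
L(1/2,\pi\times\pi_\chi)\ll_{\pi,E,\cc,\p}q^{(2/3-\delta)n},
\]
where $\delta>0$ is an absolute constant. One can take $\delta=10^{-27}$.
\end{theo}

\begin{cor}
Let $f$ be a holomorphic or Maass newform with trivial nebentypus, $E$ a real or imaginary quadratic field, and $p$ an odd prime. Let $\chi$ be a ring class character of $E$ of conductor $p^n$, with theta series $\theta_\chi$. Then
\[L(1/2,f\times\theta_\chi)\ll_{f,E,p}p^{(2/3-\delta)n}.\]
In particular $L(A/E,\chi,1)\ll_{A,E,p}p^{(2/3-\delta)n}$ for every elliptic curve $A/\Q$.
\end{cor}

\begin{rem}
We comment on the scope of Theorem \ref{Theo:main}.
\begin{enumerate}
\item The prime $\p$ may be split, inert or ramified in $E$, and $\pi$ may be ramified at $\p$. There is no condition at the Archimedean places, and the Ramanujan conjecture is not assumed.
\item The proof uses neither Fourier expansions nor the Voronoi formula. This is why it works over any number field and for periods on any quaternion algebra.
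\item The saving is far smaller than the one in \cite{HMSS}, and we have not tried to optimize it. Primes above $2$ and the split algebra $E=F\times F$ are not treated.
\end{enumerate}
\end{rem}

\subsubsection{A bilinear estimate}
Let $O$ be the ring of integers of $F_\p$, with uniformizer $\varpi$, and let $\psi$ be an additive character of $F_\p$ with conductor $O$. Call a finitely supported complex measure $\mu$ on $O^2$ \emph{$m$-regular} if $|\mu|$ gives mass at most $q^{-2m}$ to each residue class modulo $\p^m$.

\begin{theo}\label{Theo:bilinear}
Let $\eta=5\cdot10^{-24}$. Suppose that $\mu,\nu$ are $m$-regular and that $\Lambda\in F_\p$ satisfies $q^{2m}\le|\Lambda|\le q^{50m}$. Then
\[
\iint\psi\left(\frac{\Lambda(w-w')^2}{1+\varpi(x'-x)}\right)d\mu(x,w)\,d\nu(x',w')\ll_{F_\p}q^{-\eta m}.
\]
\end{theo}

\begin{rem}
The integrand oscillates on a scale much finer than $q^{-m}$, and nothing is assumed about $\mu$ and $\nu$ on that scale. The corresponding statement is false for a phase such as $\Lambda(xx'+ww')$ over $\Q_p$ with $|\Lambda|$ allowed to be small, and Fourier analysis at the scale $q^{-m}$ gives no information when $|\Lambda|$ is large. What the proof uses is that $1/(1+\varpi(x'-x))$ has infinite rank as a kernel in $x,x'$.
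\end{rem}

\subsection{Basic strategies}
\subsubsection{One test vector for a small family of characters}
Write $n=r+k$ with $r$ slightly larger than $n/3$. On the $r$-th congruence subgroup $T(r)$ of the local torus, $\chi$ is an additive character. We use a test vector on which a compact open subgroup containing $T(r)$ acts by a character, and whose matrix coefficient vanishes on the rest of the torus. The local Waldspurger integral is then a volume, and one vector serves all characters with the same restriction to $T(r)$. Eigenvectors of compact open subgroups were used in this way for toric periods by Hu and Nelson \cite{HN}, and by Hu \cite{Hu} to isolate small families. Waldspurger's formula leaves us with the sum of the absolute values of one automorphic form at about $q^r$ points.

\subsubsection{Large values}
We bound this sum by the duality argument of Hal\'asz and Montgomery \cite[Chapter 9]{IK}, carried out inside a representation of $\PGL_2(O)$ of dimension about $q^k$. (Compare \cite{MW} for large values of Dirichlet $L$-functions in the depth aspect.) The entries of the Gram matrix are Kloosterman sums, typically of size $q^{-k/2}$. Taking absolute values gives
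\[L(1/2,\pi\times\pi_\chi)\ll q^k+q^{r+k/2},\]
which is the Weyl bound at $r=n/3$. Thus any power saving from the phases of the entries suffices.

\subsubsection{Cancellation in the Gram matrix}
These phases are the ones in Theorem \ref{Theo:bilinear}. The points at which they are evaluated have no visible additive structure, but the spectral gap controls their distribution at a coarse scale. Vinogradov's method \cite{Vin}, \cite[Section 8.5]{IK} is normally applied to integers in an interval. We observe that its mechanism of nested intervals needs only coarse equidistribution, and this proves Theorem \ref{Theo:bilinear}.

\subsection{The structure of the paper}
Section \ref{Sec2} fixes notation and states the results that we quote. The test vector and its matrix coefficient are the subject of Section \ref{Sec3}. Theorem \ref{Theo:bilinear} is proved in Section \ref{Sec4}, the large value estimate in Section \ref{Sec5}, and Theorem \ref{Theo:main} in Section \ref{Sec6}.

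\section{Preliminaries}\label{Sec2}
\subsection{Notations}
Write $\A$ for the adeles of $F$ and $\A^\p$ for the adeles away from $\p$. For a group $G$ over $F$, put $[G]=G(F)\backslash G(\A)$. We also write $\p$ for the maximal ideal of $O$. We normalize $|\varpi|=q^{-1}$ and $\Vol(O)=1$. The character $\psi$ is trivial on $O$ but not on $\p^{-1}$. Implied constants may always depend on $F_\p$.

Matrices are identified with their images in $\PGL_2(F_\p)$. Put
\[n(x)=\mat1x01,\qquad a(y)=\mat y001,\qquad a_r=a(\varpi^r).\]
Let $K=\PGL_2(O)$ have volume $1$. For $m\ge1$ let $K(m)$ be its principal congruence subgroup of level $\p^m$, and let $J(m)=n(O)K(m)$. Then
\[[K:K(m)]\asymp q^{3m},\qquad[K:J(m)]\asymp q^{2m}.\]
The group $K$ acts on $\PP^1(O/\p^m)$ by M\"obius transformations.

\subsection{The torus and its characters}
Let $T$ be the torus $E^\times/F^\times$, so that $[T]$ is compact. A ring class character of conductor $\mathfrak f$ is a finite order character of $[T]$ which is trivial on the units of the profinite completion of $O_F+\mathfrak fO_E$, with $\mathfrak f$ the largest such ideal.

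Since $q$ is odd, $E_\p=F_\p[X]/(X^2-D)$ with $|D|\in\{1,q^{-1}\}$. We identify $T(F_\p)$ with the group of invertible matrices $\left(\begin{smallmatrix}\alpha&b\\bD&\alpha\end{smallmatrix}\right)$ modulo scalars. For $j\ge1$ put
\[t(b)=\mat1b{bD}1,\qquad T(j)=\{t(b):b\in\p^j\}\subset K.\]
If $\chi$ has conductor $\cc\p^n$ with $n\ge2$, then $\chi_\p$ is trivial on $T(n)$ but not on $T(n-1)$. Note that
\begin{equation}\label{Eq:conj}
a_r^{-1}t(\varpi^rb)a_r=\mat1b{bD\varpi^{2r}}1\in n(b)K(2r)\quad(b\in O),\qquad T(1)\cap a_rKa_r^{-1}=T(r).
\end{equation}

\begin{lem}\label{Lem:char}
Let $n/3\le r<n$. There is $\lambda\in F_\p$ with $|\lambda|=q^{n-r}$ such that $\chi_\p(t(\varpi^rb))=\psi(-\lambda b)$ for all $b\in O$.
\end{lem}
\begin{proof}
We have $t(b)t(b')=t\bigl((b+b')/(1+Dbb')\bigr)$. Hence $\chi_\p(t(b))$ depends only on $b$ modulo $\p^n$. For $b,b'\in\p^r$ the argument on the right is congruent to $b+b'$ modulo $\p^{3r}\subset\p^n$. So $b\mapsto\chi_\p(t(b))$ is an additive character of $\p^r$, trivial on $\p^n$ and not on $\p^{n-1}$.
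\end{proof}

\subsection{Waldspurger's formula}\label{Sec:Wald}
Let $B\supset E$ be a quaternion algebra over $F$, let $G=B^\times/F^\times$, and let $\Pi$ be the Jacquet--Langlands transfer of $\pi$ to $G$ when it exists. For a smooth vector $\varphi_v\in\Pi_v$, the integral
\[\alpha_v(\varphi_v,\chi_v)=\int_{T(F_v)}\langle\Pi_v(t)\varphi_v,\varphi_v\rangle\chi_v(t)\,dt\]
converges absolutely. Archimedean vectors are always taken to be finite under a maximal compact subgroup. We use the following results of Waldspurger \cite{Wal}, Tunnell \cite{Tun} and Saito \cite{Sai}; see also \cite[Section 1.4]{YZZ}.
\begin{enumerate}
\item[(W1)] $\alpha_v(\cdot,\chi_v)$ is not identically zero if and only if $\Hom_{T(F_v)}(\Pi_v\otimes\chi_v,\C)\ne0$. This holds for exactly one isomorphism class of local algebras $B_v$, which is the matrix algebra if $v$ splits in $E$.
\item[(W2)] If $L(1/2,\pi\times\pi_\chi)\ne0$, there is a global $B\supset E$ for which $\Pi$ exists and the condition in (W1) holds at every place.
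\item[(W3)] Let $S$ be a finite set of places, sufficiently large in terms of $\pi$, $E\subset B$, $\cc$ and $\p$. If $\Phi=\otimes\varphi_v\in\Pi$, with unit vectors $\varphi_v$ that are spherical outside $S$, then
\[\Bigl|\int_{[T]}\Phi(t)\chi(t)\,dt\Bigr|^2=c_S\,L^S(1/2,\pi\times\pi_\chi)\prod_{v\in S}\alpha_v(\varphi_v,\chi_v),\]
where $c_S>0$ is independent of $\chi$ and $\Phi$.
\end{enumerate}

\subsection{The spectral gap}
Suppose that $B$ is split at $\p$. Let $\rho$ be the right regular representation on $L^2([G])$. Let $L^2_0$ be the orthogonal complement of the characters $\omega\circ\mathrm{nrd}$, where $\omega$ runs over Hecke characters with $\omega^2=1$. By the Jacquet--Langlands correspondence and the bound $1/4$ of Gelbart and Jacquet \cite{GJ} towards the Ramanujan conjecture, the tensor square of $L_0^2$ is a tempered representation of $G(F_\p)$. By \cite{CHH}, for $K(m)$-invariant $f_1,f_2\in L^2_0$ we therefore have
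\begin{equation}\label{Eq:gap}
|\langle\rho(a_r^{-1})f_1,f_2\rangle|\le[K:K(m)]\,\Xi(a_r)^{1/2}\|f_1\|_2\|f_2\|_2\ll q^{3m-r/5}\|f_1\|_2\|f_2\|_2.
\end{equation}
Here $\Xi(a_r)\ll(r+1)q^{-r/2}$ is the Harish-Chandra function.

\subsection{Complete exponential sums}
Let $P\in F_\p[x]$ have degree at most $M$, and let $\|P\|$ be the largest absolute value of its nonconstant coefficients. Hua's estimate \cite{Hua}, applied to moduli that are powers of $\p$, gives
\begin{equation}\label{Eq:Hua}
\int_O\psi(P(x))\,dx\ll_M(1+\|P\|)^{-1/(M+1)}.
\end{equation}

\section{The test vector and its matrix coefficient}\label{Sec3}
In this section $\pi$ stands for the local component $\pi_\p$. It is unitary and generic. We work in its Kirillov model, which contains $C_c^\infty(F_\p^\times)$ and in which
\[\pi(n(b)a(y))\varphi(\xi)=\psi(b\xi)\varphi(y\xi).\]

\subsection{The test vector and its $K$-type}
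Fix $k_0\ge2$ such that $K(k_0)$ fixes the characteristic function $1_{O^\times}$.

\begin{defn}
For $|\lambda|=q^k$ with $k\ge k_0$, let $\varphi_\lambda\in\pi$ be the positive multiple of $1_{\lambda+O}$ of norm one. Let $V_\lambda$ be the span of its $K$-translates.
\end{defn}

\begin{lem}\label{Lem:Ktype}
We have $\dim V_\lambda\le2q^k$. The vector $\varphi_\lambda$ is fixed by $K(k)$, and $\pi(n(b))\varphi_\lambda=\psi(\lambda b)\varphi_\lambda$ for $b\in O$. For $\kappa\in K$,
\begin{equation}\label{Eq:MC}
\langle\pi(\kappa)\varphi_\lambda,\varphi_\lambda\rangle=\int_{z\in O,\ \kappa z\in O}\psi\bigl(\lambda(\kappa z-z)\bigr)\,dz.
\end{equation}
\end{lem}
\begin{proof}
The action of $n(O)$ is clear. Put $\varphi'=1_{\lambda O^\times}=\pi(a(\lambda^{-1}))1_{O^\times}$. This vector is fixed by $n(\p^k)$ and by $a(O^\times)$. It is also fixed by the lower unipotent matrices in $K$, since conjugation by $a(\lambda)$ moves them into $K(k)$. These groups generate the stabilizer in $K$ of $0\in\PP^1(O/\p^k)$. So there is a $K$-equivariant map
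\[\iota:\C[\PP^1(O/\p^k)]\to\pi,\qquad\delta_{\kappa\cdot0}\mapsto\pi(\kappa)\varphi'.\]
Let $\mathbf e(z)=\psi(-\lambda z)$ for $z\in O/\p^k$, and let $\mathbf e$ vanish at the other points. Then
\[\iota(\mathbf e)(\xi)=\sum_{b\in O/\p^k}\psi(b(\xi-\lambda))1_{\lambda O^\times}(\xi)=q^k1_{\lambda+O}(\xi).\]
This gives the bound for the dimension and the invariance under $K(k)$.

The function $\mathbf e$ lies in the space $W$ of functions whose sum over each fibre of $\PP^1(O/\p^k)\to\PP^1(O/\p^{k-1})$ is zero. This space is irreducible, as in \cite{Cas}. Indeed $K$ has $k+1$ orbits on pairs of points of $\PP^1(O/\p^k)$, while the filtration of $\C[\PP^1(O/\p^k)]$ by level already has $k+1$ nonzero steps. By Schur's lemma $\iota|_W$ is a multiple of an isometry. Hence the left side of \eqref{Eq:MC} equals $q^{-k}\sum_z\mathbf e(z)\overline{\mathbf e(\kappa z)}$, as claimed.
\end{proof}

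\subsection{The local period}
\begin{prop}\label{Prop:period}
Let $n=r+k$ with $r\ge n/3$ and $k\ge k_0$, and let $\lambda$ be as in Lemma \ref{Lem:char}. Then
\[\alpha_\p(\pi(a_r)\varphi_\lambda,\chi_\p)=\Vol(T(r))\asymp q^{-r}.\]
\end{prop}
\begin{proof}
Since $2r\ge k$, it follows from \eqref{Eq:conj} and Lemmas \ref{Lem:char} and \ref{Lem:Ktype} that $T(r)$ acts on $\pi(a_r)\varphi_\lambda$ by $\chi_\p^{-1}$. It remains to show that $\langle\pi(g)\varphi_\lambda,\varphi_\lambda\rangle=0$ for $g=a_r^{-1}ta_r$ with $t\notin T(r)$. Write
\[g=\mat\alpha\beta\gamma\alpha,\qquad\beta=b\varpi^{-r},\quad\gamma=bD\varpi^r,\quad\max(|\alpha|,|b|)=1,\quad\Delta=\alpha^2-Db^2.\]
Choose $x$ with $|x|=q^{1-k}$ and $\psi(\lambda x)\ne1$.

Suppose first that $\min(|\alpha|,|b|)>q^{-r}$. Then $|\alpha\beta|\ge q$, so $\epsilon=x\Delta/(\alpha\beta)$ lies in $\p^k$. Moreover $\alpha/\beta$, $\gamma/\beta$ and $\gamma/\alpha$ lie in $\p$. Therefore
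\[g^{-1}a(1+\epsilon)g=1+x\mat{\alpha/\beta}1{-\gamma/\beta}{-\gamma/\alpha}\in n(x)K(k).\]
Thus $a(1+\epsilon)$ fixes $\varphi_\lambda$ and multiplies $\pi(g)\varphi_\lambda$ by $\psi(\lambda x)$, so the two vectors are orthogonal.

Otherwise, as $t\notin T(r)$, we have $|b|=1$ and $|\alpha|\le q^{-r}$. Then $|\Delta|=|D|\ge q^{-1}$ and
\[g^{-1}n(x)g=1+\frac x\Delta\mat{\alpha\gamma}{\alpha^2}{-\gamma^2}{-\alpha\gamma}\in K(k).\]
Now $n(x)$ fixes $\pi(g)\varphi_\lambda$ and multiplies $\varphi_\lambda$ by $\psi(\lambda x)$, and we conclude in the same way.
\end{proof}

\subsection{Inner products of translates}
Every $\kappa\in K$ whose lower left entry is a unit can be written as
\begin{equation}\label{Eq:coords}
\kappa=\mat x{-y}10n(b),\qquad x,b\in O,\quad y\in O^\times.
\end{equation}
Here $x=\kappa\cdot\infty$, and the class of $(x,y)$ modulo $\p^m$ determines the coset $\kappa J(m)$. Up to a scalar of modulus one, $\pi(\kappa)\varphi_\lambda$ equals
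\[\varphi_{x,y}=\pi\left(\mat x{-y}10\right)\varphi_\lambda.\]

\begin{lem}\label{Lem:Kloosterman}
Let $c=x'-x$ and $|c|=q^{-j}$ with $0\le j\le k-2$. Then
\begin{equation}\label{Eq:Kl}
\langle\varphi_{x,y},\varphi_{x',y'}\rangle=q^{(j-k)/2}\sum_{\substack{u^2=yy'\\u\equiv y\bmod\p^j}}\mathfrak g\Bigl(\frac{\lambda u}c\Bigr)\,\psi\Bigl(\frac{\lambda(y+y'-2u)}c\Bigr),
\end{equation}
where $\mathfrak g(\zeta)\ll1$ depends only on the coset $\zeta(1+\p)$. For all $j\ge0$ the inner product is $O(q^{(j-k)/2})$.
\end{lem}
\begin{proof}
We apply \eqref{Eq:MC} to
\[\kappa=\mat{x'}{-y'}10^{-1}\mat x{-y}10=\mat{y'}0cy.\]
For $z\in O$, we have $\kappa z\in O$ exactly when $u=cz+y$ is a unit. Also $\kappa z-z=(y+y'-u-yy'/u)/c$. So the inner product is
\[q^j\,\psi\Bigl(\frac{\lambda(y+y')}c\Bigr)\int_{(y+\p^j)\cap O^\times}\psi\Bigl(-\frac\lambda c\Bigl(u+\frac{yy'}u\Bigr)\Bigr)du.\]
Put $N=k+j$ and $N'=\lfloor N/2\rfloor$. As $N'\ge j+1$, the domain is stable under multiplication by $1+\p^{N'}$. On the coset $u(1+\p^{N-N'})$ the phase is linear modulo $O$, and the integral over this coset vanishes unless $u^2\equiv yy'\bmod\p^{N'}$.

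By Hensel's lemma we are left with the cosets $u(1+\p^{N'})$, where $u$ is as in \eqref{Eq:Kl}. Since $3N'\ge N$, such a coset contributes
\[\psi\Bigl(-\frac{2\lambda u}c\Bigr)\int_{\p^{N'}}\psi\Bigl(-\frac{\lambda u}cz^2\Bigr)dz.\]
The last integral is $O(q^{-N/2})$. It depends only on $(\lambda u/c)(1+\p)$, because $2N'+1\ge N$. This proves \eqref{Eq:Kl}. The final bound follows for $j\le k-2$, and is trivial for larger $j$.
\end{proof}

\section{Vinogradov's method for coarsely distributed points}\label{Sec4}
In this section we prove Theorem \ref{Theo:bilinear}. Throughout,
\[d=10^5,\qquad s=10^{11},\]
so that $s\ge(3d+1)(3d+3)$.

\subsection{Sums of monomials}
\begin{lem}\label{Lem:density}
Let $(x_1,w_1),\dots,(x_s,w_s)$ be independent Haar-distributed points of $O^2$. Then
\[\Bigl(\sum_{a=1}^sx_a^iw_a^j\Bigr)_{1\le i\le d,\ 0\le j\le2}\]
has a bounded density with respect to the Haar measure on $O^{3d}$.
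\end{lem}
\begin{proof}
The Fourier transform of its law is $I(\xi)^s$, where
\[I(\xi)=\iint_{O^2}\psi\Bigl(\sum_{i,j}\xi_{ij}x^iw^j\Bigr)dx\,dw.\]
Replace $w$ by $w+x^{d+1}$. For fixed $w$ we obtain a polynomial in $x$ of degree at most $3d+2$. The exponents $i+j(d+1)$ are distinct and positive, and the coefficient of $x^{i+j(d+1)}$ is $\sum_{j'\ge j}\binom{j'}jw^{j'-j}\xi_{ij'}$. This is a unipotent transformation of $\xi$ over $O$, so it preserves the maximum norm $\|\xi\|$. By \eqref{Eq:Hua}, $I(\xi)^s\ll(1+\|\xi\|)^{-3d-1}$. This is integrable on $F_\p^{3d}$, and the lemma follows by Fourier inversion.
\end{proof}

\subsection{Reduction to nested balls}
Write $|\Lambda|=q^N$, so that $2m\le N\le50m$. Put
\[h=\lceil N/d\rceil,\qquad e=\lfloor m/(3d)\rfloor,\qquad h_l=h+le\quad(0\le l\le d).\]
We may assume that $m$ is larger than an absolute constant. Then
\begin{equation}\label{Eq:params}
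h_d+de\le m,\qquad h_d\ge m/4,\qquad N-40000(h+1)\ge m.
\end{equation}
For the last inequality, note that the left side is at least $0.6N-80000$.

By adding point masses to $|\mu|$ and $|\nu|$, we find finitely supported probability measures $\tilde\mu\ge|\mu|$ and $\tilde\nu\ge|\nu|$ whose reductions modulo $\p^m$ are exactly uniform. Write $z=(x,w)$ and $z'=(x',w')$. Let $\Theta(z,z')$ be the argument of $\psi$ in Theorem \ref{Theo:bilinear}, and let $S$ be the double integral there. For $x_0\in O$ and $0\le l<d$, define
\[f_l(x_0,z')=q^{h_l}\int_{x\in x_0+\p^{h_l}}\psi(\Theta(z,z'))\,d\mu(z).\]
Then $S=\iint f_0\,dx_0\,d\nu$. As a function of $x_0$, $f_l$ is constant on each coset of $\p^{h_l}$, where it equals the average of $f_{l+1}$. By Jensen's inequality, for $p\ge1$ the average of $|f_{l+1}|^p$ on such a coset is at least $|f_l|^p$. Applying this for $l=d-2,\dots,0$ in turn gives
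\[\int_O\prod_{l=0}^{d-1}|f_l|^s\,dx_0\ge\int_O|f_0|^{ds}\,dx_0.\]
By H\"older's inequality there is therefore some $x_0\in O$, fixed from now on, such that
\begin{equation}\label{Eq:nested}
|S|^{ds}\le\int\prod_{l=0}^{d-1}|f_l(x_0,z')|^s\,d\tilde\nu(z')=\int\theta(z')\prod_{l=0}^{d-1}f_l(x_0,z')^s\,d\tilde\nu(z'),
\end{equation}
for a suitable function $\theta$ with $|\theta|=1$.

Put $y=(1+\varpi(x'-x_0))^{-1}\in1+\p$. For $x\in x_0+\p^h$, expanding the geometric series and using $dh\ge N$ gives
\[\Theta(z,z')\equiv\Lambda(w-w')^2\sum_{i=0}^d\varpi^iy^{i+1}(x-x_0)^i=\mathbf u(z)\cdot\mathbf v(z')\pmod O.\]
The vectors here are indexed by $0\le i\le d$, $0\le j\le2$, and are given by
\[\mathbf u_{ij}=(x-x_0)^iw^j,\qquad\mathbf v_{i2}=\Lambda\varpi^iy^{i+1},\quad\mathbf v_{i1}=-2w'\mathbf v_{i2},\quad\mathbf v_{i0}=w'^2\mathbf v_{i2}.\]

For each $0\le l<d$, draw $s$ points from $\tilde\mu$ conditioned on $x\in x_0+\p^{h_l}$, all $ds$ points being independent. This condition has $\tilde\mu$-measure exactly $q^{-h_l}$. Let $X_l$ be the sum of $\mathbf u$ over the $l$-th group of points, and let $X=X_0+\dots+X_{d-1}$. Expanding the product in \eqref{Eq:nested} and using $|\mu|\le\tilde\mu$, we get
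\begin{equation}\label{Eq:SH}
|S|^{ds}\le\mathbb E|H(X)|,\qquad H(Y)=\int\theta(z')\psi(Y\cdot\mathbf v(z'))\,d\tilde\nu(z').
\end{equation}

\subsection{The distribution of $X$}
Let $L_l=\prod_{i,j}\p^{ih_l}$, so that $X_l\in L_l$ and $L_0\supset L_1\supset\dots\supset L_d$. Give $L_0$ its Haar probability measure.

\begin{lem}\label{Lem:first}
We have $\mathbb E|H(X)|^{2s}\ll q^{30000m}\int_{L_0}|H(Y)|^{2s}\,dY$.
\end{lem}
\begin{proof}
Write the points of the $l$-th group as $(x_0+\varpi^{h_l}\xi_a,w_a)$. The class of $X_l$ in $L_l/L_{l+1}$ is given by the sums $\sum_a\xi_a^iw_a^j$ modulo $\p^{ie}$, for $i\ge1$. These depend only on the pairs $(\xi_a,w_a)$ modulo $\p^{de}$, which are uniformly distributed by \eqref{Eq:params}. So by Lemma \ref{Lem:density}, $X_l$ lies in any given coset of $L_{l+1}$ with probability $O([L_l:L_{l+1}]^{-1})$.

If the class of $X$ modulo $L_d$ is prescribed, then $X_0,\dots,X_{l-1}$ determine $X_l$ modulo $L_{l+1}$. By independence, $X$ lies in any given coset of $L_d$ with probability $O([L_0:L_d]^{-1})$.

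The function $H$ is invariant under $M=\prod_{i,j}\p^N$. Hence on each coset of $L_d$, the supremum of $|H|^{2s}$ is at most $[L_d:L_d\cap M]$ times its mean. Since $ih_d\ge N$ for $i\ge200$, this index is at most $q^{3\cdot200N}\le q^{30000m}$.
\end{proof}

\subsection{The mean value of $H$}
\begin{lem}\label{Lem:second}
We have $\int_{L_0}|H(Y)|^{2s}\,dY\ll q^{-40000m}$.
\end{lem}
\begin{proof}
Let $z'_1,\dots,z'_{2s}$ be independent with law $\tilde\nu$. By orthogonality, the integral is at most the probability that $\sum_{a\le s}(\mathbf v(z'_a)-\mathbf v(z'_{s+a}))$ lies in the lattice dual to $L_0$. In the coordinate $(i,2)$ this event says that
\[\sum_{a\le s}\bigl(y_a^{i+1}-y_{s+a}^{i+1}\bigr)\in\p^{N-i(h+1)}.\]
By \eqref{Eq:params}, these sums then vanish modulo $\p^m$ for $1\le i\le40000$.

Each $y_a$ is uniformly distributed among the classes modulo $\p^m$ contained in $1+\p$. So at the cost of a factor $q^s=O(1)$ we may replace $y_1,\dots,y_s$ by Haar-distributed points of $O$. For fixed $y_{s+1},\dots,y_{2s}$, Lemma \ref{Lem:density} shows that the $40000$ congruences hold with probability $O(q^{-40000m})$.
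\end{proof}

By \eqref{Eq:SH}, H\"older's inequality and the last two lemmas, $|S|^{2ds^2}\ll q^{-10^4m}$. As $10^4/(2ds^2)=\eta$, Theorem \ref{Theo:bilinear} follows.\qed

\section{Large values of the test vector}\label{Sec5}
In this section $r,k,m$ are positive integers and $|\lambda|=q^k$. We put $j_0=\lfloor\eta m/8\rfloor$ and assume that
\begin{equation}\label{Eq:range}
r\ge20m,\qquad k\ge\max(k_0,\,2m,\,j_0+2),\qquad k+j_0\le50m.
\end{equation}

\subsection{The Gram matrix}
\begin{defn}
A finite family $(\kappa_i)_{i\in\I}$ in $K$ is \emph{$C$-separated} if each point of $\PP^1(O/\p^r)$ is the reduction of $\kappa_i\cdot\infty$ for at most $C$ indices. It is \emph{spread out} if each coset in $K/J(m)$ contains $\kappa_i$ for at most $q^{r-2m+j_0/2}$ indices.
\end{defn}

\begin{prop}\label{Prop:Gram}
Let $(\kappa_i)_{i\in\I}$ be $C$-separated, let $|\epsilon_i|\le1$, and put $\varphi=\sum_i\epsilon_i\pi_\p(\kappa_i)\varphi_\lambda$.
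\begin{enumerate}
\item We have $\|\varphi\|^2\ll_C|\I|(1+q^{r-k/2})$.
\item If the family is also spread out, then $\|\varphi\|^2\ll_Cq^r+q^{2r-k/2-j_0/2}$.
\end{enumerate}
\end{prop}
\begin{proof}
Left translation by $K$ preserves the hypotheses and the norm. Split the family according to whether the lower left entry of $\kappa_i$ is a unit, and translate the second part by the Weyl element. We may thus assume that every $\kappa_i$ has the form \eqref{Eq:coords}. After adjusting the $\epsilon_i$,
\begin{equation}\label{Eq:Gram}
\|\varphi\|^2=\sum_{i,i'}\epsilon_i\overline{\epsilon_{i'}}\langle\varphi_{x_i,y_i},\varphi_{x_{i'},y_{i'}}\rangle.
\end{equation}

For given $i$ and $0\le j\le r$, there are $O(q^{r-j})$ indices $i'$ with $|x_{i'}-x_i|\le q^{-j}$. We use Lemma \ref{Lem:Kloosterman}, and the trivial bound $1$ when $|x_{i'}-x_i|\le q^{-r}$. For any $j_1\ge0$, the pairs with $|x_{i'}-x_i|\le q^{-j_1}$ then contribute
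\begin{equation}\label{Eq:close}
\ll|\I|\Bigl(1+\sum_{j_1\le j<r}q^{r-j}q^{(j-k)/2}\Bigr)\ll|\I|\bigl(1+q^{r-k/2-j_1/2}\bigr)
\end{equation}
to \eqref{Eq:Gram}. Taking $j_1=0$ proves (1).

For (2) we have $|\I|\ll q^r$, so \eqref{Eq:close} with $j_1=j_0+1$ is acceptable. To treat the other pairs, fix the classes of $(x_i,y_i)$ and $(x_{i'},y_{i'})$ modulo $\p^{j_0+1}$, with representatives $(x_0,y_0)$ and $(x_0',y_0')$. There are $O(q^{4j_0})$ choices. Put $c_0=x_0'-x_0$, so that $|c_0|=q^{-j}$ with $j\le j_0$.

By Lemma \ref{Lem:Kloosterman} the inner products vanish unless $y_0y_0'$ is a square. For each of its two square roots $u_0$, introduce on the two classes the coordinates
\[\tilde x=\frac{x-x_0}{\varpi c_0},\quad w=\sqrt{y/y_0},\qquad\tilde x'=\frac{x'-x_0'}{\varpi c_0},\quad w'=\frac{u_0}{y_0}\sqrt{y'/y_0'},\]
with square roots taken in $1+\p$. These all lie in $O$. The square root of $yy'$ congruent to $u_0$ is $u=y_0ww'$, and
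\[\frac{\lambda(y+y'-2u)}{x'-x}=\frac{\Lambda(w-w')^2}{1+\varpi(\tilde x'-\tilde x)},\qquad\Lambda=\frac{\lambda y_0}{c_0},\quad|\Lambda|=q^{k+j}.\]
The congruence condition and the factor $\mathfrak g$ in \eqref{Eq:Kl} are constant on our pair of classes.

The class of $(\tilde x,w)$ modulo $\p^m$ determines that of $(x,y)$, and hence the coset in $K/J(m)$. As the family is spread out, the measure
\[q^{-r-j_0/2}\sum_i\epsilon_i\delta_{(\tilde x_i,w_i)},\]
with $i$ running over the first class, is $m$-regular. The same holds for the second class. By \eqref{Eq:range}, Theorem \ref{Theo:bilinear} applies. So the remaining pairs contribute
\[\ll q^{4j_0}\cdot q^{(j_0-k)/2}\cdot q^{2r+j_0}\cdot q^{-\eta m}\le q^{2r-k/2-j_0/2},\]
because $\eta m\ge8j_0$.
\end{proof}

\subsection{The points of a toric orbit}
Let $B$ be a quaternion algebra over $F$ that is split at $\p$. Put $G=B^\times/F^\times$ and identify $G(F_\p)$ with $\PGL_2(F_\p)$. Give $[G]$ the quotient of a product Haar measure on $G(\A^\p)\times G(F_\p)$; its volume is finite.

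Fix a compact set $\mathcal C\subset G(\A)$. Fix also a compact set $\Omega\subset G(\A^\p)$ that is right invariant under a compact open subgroup of the finite part of $G(\A^\p)$. Implied constants may depend on these data. As $G(F)$ is discrete,
\begin{equation}\label{Eq:discrete}
\#\{\gamma\in G(F):\tau^{-1}\gamma\tau\in\Omega\Omega^{-1}\times K\}\ll1\qquad(\tau\in\mathcal C).
\end{equation}

Let $\mathcal T$ be a set of representatives for $T(1)/T(r)$, so that $|\mathcal T|=q^{r-1}$. Fix $\tau\in\mathcal C$.

\begin{defn}
For $g\in G(\A)$ put
\[\I(g)=\{(t,\gamma)\in\mathcal T\times G(F):(\tau ta_r)^{-1}\gamma g\in\Omega\times K\}.\]
For $i=(t,\gamma)\in\I(g)$ put $\kappa_i=(g^{-1}\gamma^{-1}\tau)_\p\,ta_r\in K$. For $\sigma\in K/J(m)$, let $\mathcal N(g,\sigma)$ be the number of $i\in\I(g)$ with $\kappa_i\in\sigma$.
\end{defn}

\begin{lem}\label{Lem:sep}
The family $(\kappa_i)_{i\in\I(g)}$ is $O(1)$-separated, uniformly in $g\in G(\A)$ and $\tau\in\mathcal C$.
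\end{lem}
\begin{proof}
The stabilizer in $K$ of $\infty\in\PP^1(O/\p^r)$ is contained in $a_r^{-1}Ka_r$. So the reduction of $\kappa_i\cdot\infty$ determines the coset $\kappa_ia_r^{-1}K=(g^{-1}\gamma^{-1}\tau)_\p K$. If $(t,\gamma)$ and $(t',\gamma')$ give the same reduction, then $\tau^{-1}\gamma'\gamma^{-1}\tau\in\Omega\Omega^{-1}\times K$. By \eqref{Eq:discrete} there are $O(1)$ possibilities for $\gamma$. Finally $\gamma$ determines $ta_rK=(\tau^{-1}\gamma g)_\p K$, and hence $t$ by \eqref{Eq:conj}.
\end{proof}

The next lemma follows the usual thickening argument, used for toric periods in \cite{Ven}.

\begin{lem}\label{Lem:coarse}
Uniformly in $\tau\in\mathcal C$,
\[\int_{[G]}\sum_{\sigma\in K/J(m)}\mathcal N(g,\sigma)^2\,dg\ll q^{2r-2m}.\]
\end{lem}
\begin{proof}
Write $J=J(m)$ and $f(g)=\mathcal N(g,J)$. For $\kappa\in K$ we have $\mathcal N(g,\kappa J)=f(g\kappa)$. So the left side is $[K:J]\,\|f\|_2^2$, and we must show that $\|f\|_2\ll q^{r-2m}$.

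By \eqref{Eq:conj}, the set $U=T(1)a_rJ$ is the disjoint union of the cosets $ta_rJ$ with $t\in\mathcal T$. Hence
\[f(g)=\sum_{\gamma\in G(F)}1_{\Omega\times U}(\tau^{-1}\gamma g),\qquad\Vol(U)\asymp q^{r-2m}.\]
Let $K'=T(1)K(m)$, a subgroup of $K$ of volume $\asymp q^{-2m}$. An element $\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ of $K(m)$ is the product of $t(b/d)$ and a lower triangular element of $K(m)$, and the latter remains in $K(m)$ under $x\mapsto a_r^{-1}xa_r$. Therefore $U=K'a_rJ$.

Put $f_0(g)=\sum_\gamma1_{\Omega\times K'}(\tau^{-1}\gamma g)$, and let $P_J$ be the orthogonal projection onto $J$-invariant functions. The function $x\mapsto\Vol(J)^{-1}\int_J1_{K'}(xja_r^{-1})\,dj$ is supported and constant on the double coset $U$, and has integral $\Vol(K')$. It follows that
\[f=\frac{\Vol(U)}{\Vol(K')}\,P_J\,\rho(a_r^{-1})f_0,\qquad\frac{\Vol(U)}{\Vol(K')}\asymp q^r.\]

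The function $f_0$ is $K(m)$-invariant, and is bounded by \eqref{Eq:discrete}. Unfolding gives $\|f_0\|_1\ll q^{-2m}$, and so $\|f_0\|_2\ll q^{-m}$. Write $f_0=f_0'+f_0''$ with $f_0''\in L^2_0$ and $f_0'\perp L^2_0$. Only quadratic characters unramified outside a fixed finite set occur in $f_0'$. There are $O(1)$ of these, so $\|f_0'\|_2\ll\|f_0\|_1\ll q^{-2m}$. By \eqref{Eq:gap} and $r\ge20m$,
\[\|P_J\rho(a_r^{-1})f_0''\|_2\ll q^{3m-r/5}q^{-m}\le q^{-2m}.\]
Thus $\|f\|_2\ll q^{r-2m}$.
\end{proof}

\subsection{The global estimate}
Suppose that $\pi$ has a transfer $\Pi\subset L^2([G])$, so that $\Pi_\p=\pi_\p$. Fix a factorizable unit vector $\varphi^\p\in\bigotimes_{v\ne\p}\Pi_v$. For $\varphi\in\pi_\p$, let $\Phi[\varphi]$ be the automorphic form $\varphi^\p\otimes\varphi$. The map $\varphi\mapsto\Phi[\varphi]$ is a $G(F_\p)$-equivariant isometry.

\begin{prop}\label{Prop:large}
Under \eqref{Eq:range}, uniformly in $\tau\in\mathcal C$,
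\[\Bigl(\sum_{t\in\mathcal T}\bigl|\Phi[\varphi_\lambda](\tau ta_r)\bigr|\Bigr)^2\ll q^k\bigl(q^r+q^{2r-k/2-j_0/2}\bigr).\]
\end{prop}
\begin{proof}
Call the sum $\Sigma$. By \cite[Theorem 1]{HC}, there is $\beta\in C_c^\infty(G(\A^\p))$ with $\Pi(\beta)\varphi^\p=\varphi^\p$. Choose $\Omega$ to contain its support. Then
\[\Sigma\ll\sum_{t\in\mathcal T}\int_\Omega\bigl|\Phi[\varphi_\lambda](\tau ta_r\omega)\bigr|\,d\omega=\sum_{t\in\mathcal T}\int_\Omega\int_K\bigl|\Phi[\pi_\p(\kappa^{-1})\varphi_\lambda](\tau ta_r\omega\kappa)\bigr|\,d\kappa\,d\omega.\]
Substituting $g=\tau ta_r\omega\kappa$ and folding the integral onto $[G]$, we obtain
\begin{equation}\label{Eq:fold}
\Sigma\ll\int_{[G]}\sum_{i\in\I(g)}\bigl|\Phi[\pi_\p(\kappa_i)\varphi_\lambda](g)\bigr|\,dg.
\end{equation}

Let $\mathcal B(g)=\sum_\varphi|\Phi[\varphi](g)|^2$, where $\varphi$ runs over an orthonormal basis of $V_\lambda$. By Lemma \ref{Lem:Ktype},
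\begin{equation}\label{Eq:Bessel}
\int_{[G]}\mathcal B(g)\,dg=\dim V_\lambda\le2q^k.
\end{equation}
For fixed $g$, choose $|\epsilon_i|=1$ so that the integrand in \eqref{Eq:fold} equals $\Phi[\varphi_g](g)$, where
\[\varphi_g=\sum_{i\in\I(g)}\epsilon_i\pi_\p(\kappa_i)\varphi_\lambda\in V_\lambda.\]
The integrand is then at most $\mathcal B(g)^{1/2}\|\varphi_g\|$.

Let $\I^\sharp(g)$ be the set of indices with $\mathcal N(g,\kappa_iJ(m))>q^{r-2m+j_0/2}$. The other indices form a family that is spread out. By Lemma \ref{Lem:sep} we may apply Proposition \ref{Prop:Gram}(1) to $\I^\sharp(g)$ and Proposition \ref{Prop:Gram}(2) to its complement. This gives
\begin{equation}\label{Eq:phig}
\|\varphi_g\|^2\ll q^r+q^{2r-k/2-j_0/2}+|\I^\sharp(g)|\,(1+q^{r-k/2}).
\end{equation}
By Lemma \ref{Lem:coarse},
\[\int_{[G]}|\I^\sharp(g)|\,dg\le q^{2m-r-j_0/2}\int_{[G]}\sum_\sigma\mathcal N(g,\sigma)^2\,dg\ll q^{r-j_0/2}.\]
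So the right side of \eqref{Eq:phig} has integral $O(q^r+q^{2r-k/2-j_0/2})$ over $[G]$. The proposition now follows from \eqref{Eq:fold}, \eqref{Eq:Bessel} and the Cauchy--Schwarz inequality.
\end{proof}

\begin{rem}
The function $\mathcal B$ is only used on average, and Lemma \ref{Lem:sep} is uniform in $g$. For this reason no truncation is needed when $[G]$ is not compact.
\end{rem}

\section{Application to the Rankin--Selberg $L$-function}\label{Sec6}
We now prove Theorem \ref{Theo:main}. There are finitely many characters of each conductor, so we may assume that $n$ is large. We may also assume that $L(1/2,\pi\times\pi_\chi)\ne0$.

\subsection{Preparations}
Choose
\begin{equation}\label{Eq:choice}
m=\lfloor n/60\rfloor,\qquad j_0=\lfloor\eta m/8\rfloor,\qquad l=\lfloor j_0/3\rfloor,\qquad r=\lceil n/3\rceil+l,\qquad k=n-r.
\end{equation}
For large $n$ these satisfy \eqref{Eq:range}. Let $\lambda$ be given by Lemma \ref{Lem:char}.

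Let $B$ be the algebra provided by (W2). It can ramify only where $\pi_v$ is square-integrable, so it belongs to a finite list independent of $\chi$. We may therefore fix $B$, an embedding $E\subset B$, and a set $S$ as in (W3). By Proposition \ref{Prop:period} and (W1), $B$ is split at $\p$. By the Skolem--Noether theorem we can identify $B_\p$ with $M_2(F_\p)$ so that $T(F_\p)$ is embedded as in Section \ref{Sec2}.

Let $v\in S$, $v\ne\p$. We claim that there is a finite set of unit vectors in $\Pi_v$, independent of $\chi$, one of which satisfies $|\alpha_v(\varphi_v,\chi_v)|\gg1$. If $v$ is Archimedean or does not split in $E$, then $\chi_v$ lies in a fixed finite set and the claim follows from (W1) and (W2). If $v$ is finite and split, then $\chi_v$ lies in a fixed compact set of characters. By (W1) each character in that set admits a vector with $\alpha_v\ne0$. Since $\alpha_v(\varphi_v,\chi_v)$ is continuous in $\chi_v$, the claim follows by compactness.

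We may thus fix $\varphi^\p$. By \cite{GJ}, the local factors $L_v(1/2,\pi\times\pi_\chi)$ at the finite places of $S$ are $O(1)$. Applying (W3) to $\Phi[\pi_\p(a_r)\varphi_\lambda]$ and using Proposition \ref{Prop:period}, we get
\begin{equation}\label{Eq:LtoP}
L(1/2,\pi\times\pi_\chi)\ll q^r\Bigl(\int_{[T]}\bigl|\Phi[\varphi_\lambda](\tau a_r)\bigr|\,d\tau\Bigr)^2.
\end{equation}

\subsection{The sub-Weyl bound}
The measure on $[T]$ is invariant under $T(1)$, so the integral in \eqref{Eq:LtoP} equals
\[q^{1-r}\int_{[T]}\sum_{t\in\mathcal T}\bigl|\Phi[\varphi_\lambda](\tau ta_r)\bigr|\,d\tau.\]
As $[T]$ is compact, $\tau$ can be taken in a fixed compact set $\mathcal C$. Proposition \ref{Prop:large} gives
\[L(1/2,\pi\times\pi_\chi)\ll q^{k-r}\bigl(q^r+q^{2r-k/2-j_0/2}\bigr)=q^k+q^{r+k/2-j_0/2}.\]
By \eqref{Eq:choice} we have $k\le2n/3-l$ and
\[r+\frac k2-\frac{j_0}2=\frac{n+r-j_0}2\le\frac{2n}3+\frac{1+l-3l}2=\frac{2n}3-l+\frac12.\]
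Finally $l\ge\eta n/1440-O(1)$ and $\eta/1440>10^{-27}$. Therefore
\[L(1/2,\pi\times\pi_\chi)\ll q^{2n/3-l}\ll q^{(2/3-10^{-27})n},\]
which is Theorem \ref{Theo:main}.\qed

\end{document}
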